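# The Rayleigh and Pólya–Szegő conjectures for clamped plates in all dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that, in every dimension, the ball minimizes both the fundamental tone and the buckling load of a clamped plate among open sets of given volume. These conjectures were previously known for $n\le5$ and $n\le47$, respectively. More generally, the ball minimizes the first clamped eigenvalue of $\Delta^2-\tau\Delta$ under every tension and under every compression up to the buckling load. We determine all equality cases. The proof applies the isoperimetric inequality to $|\nabla u|^2+\Phi(u)$, where $\Phi$ is built from the distribution function of $|u|$.

## 1. Introduction

Let $n\ge2$, let $\Omega\subset\mathbb R^n$ be open with $0<|\Omega|<\infty$, and let $\Omega^*$ be a ball of the same volume. For $\tau\in\mathbb R$ put
$$Q_\tau(u)=\int(\Delta u)^2+\tau|\nabla u|^2,$$
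$$\Gamma_\tau(\Omega)=\min_{0\ne u\in H^2_0(\Omega)}\frac{Q_\tau(u)}{\int u^2},\qquad \Lambda(\Omega)=\min_{0\ne u\in H^2_0(\Omega)}\frac{\int(\Delta u)^2}{\int|\nabla u|^2}.$$
The minima exist because $H_0^2(\Omega)$ embeds compactly in $H^1_0(\Omega)$. The number $\Gamma_0$ is the fundamental tone of the clamped plate, and $\Lambda$ is its buckling load. Positive $\tau$ describes tension and negative $\tau$ compression.

Rayleigh's conjecture (1877) [16] asserts that $\Gamma_0(\Omega)\ge\Gamma_0(\Omega^*)$. The Pólya–Szegő conjecture (1951) [15] asserts that $\Lambda(\Omega)\ge\Lambda(\Omega^*)$. Both were first posed in the plane. The main obstacles are that first eigenfunctions can change sign and that symmetrization does not preserve $H^2$.

### Previous results

*Vibration.* Szegő [18] treated both planar problems assuming a first eigenfunction of one sign. Building on Talenti's two-ball method [19], Nadirashvili [14] proved Rayleigh's conjecture for $n=2$, and Ashbaugh and Benguria [2] proved it for $n=2,3$. Ashbaugh and Laugesen [5] showed that this method gives only a nonsharp constant for $n\ge4$. The cases $n=4,5$ were recently settled by Suragan [17] and, independently, by Dai, Sun and Zhang [9]. The latter authors also showed that their transformation fails for $n=6$.

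*Buckling.* Tang and Zhang [20] announced the planar case. Dai, Sun and Zhang [8] proved the conjecture for $2\le n\le47$ and showed that their calibration fails for every $n\ge48$.

*Tension and compression.* For $\tau>0$, Freitas and Leylekian [10] proved that the ball is optimal among domains with a first eigenfunction of one sign. Small compression in the plane was treated by Ashbaugh, Benguria and Mahadevan [3].

### New results

**Theorem 1.** *For every $n\ge2$,*
$$\Gamma_0(\Omega)\ge\Gamma_0(\Omega^*)\qquad\text{and}\qquad\Lambda(\Omega)\ge\Lambda(\Omega^*).$$
*Equality holds in either inequality if and only if $\Omega$ is a ball minus a relatively closed set of zero $H^2$-capacity.*

Since $\Gamma_\tau(\Omega)$ has the sign of $\tau+\Lambda(\Omega)$, Theorem 1 consists of the cases $\tau=0$ and $\tau=-\Lambda(\Omega^*)$ of the next result.

**Theorem 2.** *For every $n\ge2$ and every $\tau\ge-\Lambda(\Omega^*)$,*
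$$\Gamma_\tau(\Omega)\ge\Gamma_\tau(\Omega^*),$$
*with the same equality cases.*

Numerical computations in [1] indicate that the ball is not optimal under large compression.

The method has two further consequences.

**Theorem 3.** *If $\Omega^*$ has radius $R$, then every $u\in H^2_0(\Omega)$ satisfies*
$$\Big(\int|u|\Big)^2\le\frac{|\Omega|\,R^4}{n(n+2)^2(n+4)}\int(\Delta u)^2 .$$
*The constant is attained on the ball.*

This was known for $n=2$, and in all dimensions with $\int u$ in place of $\int|u|$ [4]. For $n\ge3$ it is the case $(p,q)=(1,2)$ of a conjecture of Bucur and Laugesen [7, Conjecture 3].

**Theorem 4.** *Let $\Omega$ be a bounded open subset of a complete noncompact $n$-manifold with $\mathrm{Ric}\ge0$ and asymptotic volume ratio $\nu>0$. Let $\Omega^*$ be a Euclidean ball of the same volume. Then $\Gamma_0(\Omega)\ge\nu^{4/n}\Gamma_0(\Omega^*)$ and $\Lambda(\Omega)\ge\nu^{2/n}\Lambda(\Omega^*)$.*

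Kristály [13] proved the first of these inequalities for $n=2,3$.

### Method

From [20, 8] we take the idea of passing to a function of $u$ and $|\nabla u|$ and correcting the Hessian energy by a divergence. In those papers the function is fixed and homogeneous. It yields, in the dimensions covered there, a stronger comparison with the Dirichlet eigenvalue of $\Omega$ itself. We do not extend that comparison.

Instead, we let the function depend on the volumes of the level sets of $|u|$. This produces two systems of level sets, and the Hardy–Littlewood inequality shows that the worst case occurs when they coincide. The sign of $u$ plays no role.

Section 3 proves a general weighted inequality, and Section 4 checks its hypotheses. The buckling inequality needs only Steps 1–3 of Proposition 6 and §4.1.

## 2. Rearrangement facts

For a function $\phi$ of the radius, write $\operatorname{div}\phi=\phi'+(n-1)\phi/r$. Thus $\int_{B_r}(\operatorname{div}\phi)(|x|)\,dx=\phi(r)|\partial B_r|$.

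Let $D$ be measurable with $|D|=|B_{R_0}|$. Let $w\in W^{1,1}(\mathbb R^n)$ be positive a.e. on $D$ and zero a.e. outside $D$. Define $r_w(t)$ by $|\{w>t\}|=|B_{r_w(t)}|$. Define the *volume radius* $\rho_w:D\to[0,R_0]$ by
$$|B_{\rho_w(x)}|=|\{w>w(x)\}|+|\{x':w(x')=w(x),\ x'_1<x_1\}|.$$
The second term only breaks ties.

The function $\rho_w$ has the same distribution as $|x|$ on $B_{R_0}$. Up to null sets, $w$ is a nonincreasing function of $\rho_w$, and $\{w>t\}=\{\rho_w<r_w(t)\}$. Since $\nabla w=0$ a.e. on each level set, $\rho_w=r_w(w)$ a.e. on $\{\nabla w\neq0\}$.

We use three standard facts. In them, $\phi\in C^1[0,R_0]$ is nonnegative and $\phi(0)=0$.

**(R1) Hardy–Littlewood.** Let $\rho,\sigma$ be two volume radii on $D$. If $F\ge0$ is nonincreasing with $F(\sigma)$ integrable, and $h$ is bounded and nondecreasing, then
$$\int_DF(\sigma)h(\rho)\ge\int_DF(\sigma)h(\sigma).$$
Indeed, $\int_{\{\sigma<r\}}h(\rho)\ge\int_{B_r}h(|x|)\,dx$ for each $r$, and one integrates over the levels of $F$.

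**(R2) Layer-cake formula.** If $\Phi$ is locally Lipschitz and nondecreasing, $\Phi(0)=0$, and $\Phi(w)$ is integrable, then
$$\int_D\Phi(w)\,(\operatorname{div}\phi)(\rho_w)=\int_0^\infty\Phi'(t)\,\phi(r_w(t))\,|\partial B_{r_w(t)}|\,dt .$$

**(R3) Isoperimetry.** Put $\delta_w(t)=\operatorname{Per}\{w>t\}-|\partial B_{r_w(t)}|$. This is nonnegative by the isoperimetric inequality. The coarea formula and (R2) give
$$\int_D\phi(\rho_w)|\nabla w|=\int_Dw\,(\operatorname{div}\phi)(\rho_w)+\int_0^\infty\phi(r_w(t))\,\delta_w(t)\,dt .$$

## 3. A weighted inequality

Fix $\tau\in\mathbb R$. Let $v$ be a smooth radial function on $\overline{B_R}$ with $v(R)=v'(R)=0$. Assume that $q=-v'/r$ is positive on $[0,R)$. On $[0,R)$ define
$$\theta=-\frac{q'}q,\qquad k=\frac\theta r,\qquad \eta=-\frac{v'}v,\qquad V=\tau-\frac{q''+(n+1)q'/r}{q}.$$
Then
$$\theta'=\theta^2+V-\tau-(n+1)k. \tag{1}$$
Also $(\Delta v-\tau v)'=Vrq=V\eta v$. Taking the divergence gives
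$$\operatorname{div}(V\eta)-V\eta^2=\frac{\Delta^2v-\tau\Delta v}{v}. \tag{2}$$

**Definition.** The profile $v$ is *admissible* if there is a constant $\beta\ge0$ such that, with $\alpha=V-\beta\theta$, the following hold on $[0,R)$:

1. $k$ is positive and nondecreasing;
2. $\alpha\ge0$;
3. $2k-\alpha$ is nondecreasing.

For an admissible profile put
$$H=\theta^2+\beta\theta,\qquad\kappa=2k-\alpha+\tau .$$
The functions $\theta$, $H$ and $\kappa$ are nondecreasing, and (1) becomes
$$\operatorname{div}\theta=H-\kappa. \tag{3}$$

**Lemma 5.** *If $v$ is admissible, then $\eta$ is nondecreasing and $\eta\le2\theta+\beta$.*

*Proof.* Let $p=-v'=rq$, extended by zero beyond $R$. Since $p'/p=1/r-\theta$ decreases, $p$ is log-concave. Hence $1/\eta(r)=\int_0^\infty p(r+s)/p(r)\,ds$ is nonincreasing.

At $r=0$, equation (1) gives $\alpha-\tau=(n+2)k$. Since $(n+2)k-\alpha$ is nondecreasing, $\alpha-\tau\le(n+2)k$ everywhere. By (1),
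$$\theta'\le\theta(\theta+\beta+1/r).$$
So $h=2\theta+\beta$ satisfies $h'/h\le\theta+\beta+1/r$, and
$$-\Big(\frac ph\Big)'=\frac ph\Big(\theta-\frac1r+\frac{h'}h\Big)\le p .$$
Integration from $r$ to $R$ gives $p/h\le v$. ∎

**Proposition 6.** *Let $v$ be admissible. Let $0\ne u\in H^2(\mathbb R^n)$, suppose that $D=\{u\ne0\}$ satisfies $|D|<|B_R|$, and let $\sigma=\rho_{|u|}$. Then*
$$Q_\tau(u)\ge\int_D\Big(\frac{\Delta^2v-\tau\Delta v}{v}\Big)(\sigma)\,u^2+2\int_0^\infty\theta(r_W(t))\,\delta_W(t)\,dt \tag{4}$$
*for a function $W\in W^{1,1}(\mathbb R^n)$ that vanishes a.e. outside $D$ and satisfies $W\ge k(0)u^2/2$.*

*Proof.* Write $|D|=|B_{R_0}|$ with $R_0<R$. All the radial functions above are smooth on $[0,R_0]$, so the integrals below converge. Spatial integrals are over $D$, since $u$, $\nabla u$ and $D^2u$ vanish a.e. outside $D$.

**Step 1: construction.** Let $s(t)=r_{|u|}(t)$. For $t\ge0$ define
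$$Z(t)=\int_0^tk(s(\xi))\,d\xi,\qquad K(t)=\int_0^tZ(\xi)\,d\xi,\qquad L(t)=\int_0^t\eta(s(\xi))\,\xi\,d\xi .$$
Extend $Z$ as an odd function and $K,L$ as even functions. Put
$$P=|\nabla u|,\qquad M=D^2u+Z(u)I,\qquad W=\tfrac12P^2+K(u)+\beta L(u),\qquad\rho=\rho_W .$$
The function $W$ has the stated properties. Subscripts will denote composition, as in $\theta_\rho=\theta(\rho)$. The chain rule gives
$$\nabla W=M\nabla u+\beta\eta_\sigma u\nabla u. \tag{5}$$
We have $\int|D^2u|^2=\int(\Delta u)^2$ and $\int Z(u)\Delta u=-\int k_\sigma P^2$. Expanding the squared Frobenius norm of $M$ therefore gives
$$Q_\tau(u)=\int|M|^2+(2k_\sigma+\tau)P^2-nZ(u)^2. \tag{6}$$

**Step 2: the level sets of $W$.** By (5),
$$|M|^2\ge2\theta_\rho P|M|-\theta_\rho^2P^2\ge2\theta_\rho|\nabla W|-2\beta\theta_\rho\eta_\sigma|u|P-\theta_\rho^2P^2 .$$
Let $\mathcal R$ be the last term in (4). By (R3) and (3),
$$2\int\theta_\rho|\nabla W|=2\int W(H_\rho-\kappa_\rho)+\mathcal R\ge2\int W(H_\rho-\kappa_\sigma)+\mathcal R .$$
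The inequality is (R1), because $W$ is a nonincreasing function of $\rho$ and $\kappa$ is nondecreasing.

Insert these bounds into (6). The coefficient of $P^2$ is
$$H_\rho-\kappa_\sigma-\theta_\rho^2+2k_\sigma+\tau=\beta\theta_\rho+\alpha_\sigma .$$
Since $P^2-2\eta_\sigma|u|P\ge-\eta_\sigma^2u^2$, we obtain
$$Q_\tau(u)\ge T_1+T_2+\beta T_3+\mathcal R, \tag{7}$$
where
$$\begin{aligned}
T_1&=\int2K(u)(H_\rho-\kappa_\sigma)-nZ(u)^2,\\
T_2&=\int\alpha_\sigma P^2,\\
T_3&=\int2L(u)(H_\rho-\kappa_\sigma)-\theta_\rho\eta_\sigma^2u^2 .
\end{aligned}$$

**Step 3: $T_1\ge0$.** The function $K(u)$ is a nonincreasing function of $\sigma$. By (R1), (3) and (R2),
$$\int2K(u)(H_\rho-\kappa_\sigma)\ge\int2K(u)(\operatorname{div}\theta)_\sigma=\int_0^\infty2Z(t)\,\theta(s(t))\,|\partial B_{s(t)}|\,dt .$$
Now $\theta(s)|\partial B_s|=nk(s)|B_s|$ and $k(s(t))=Z'(t)$. So the right side equals
$$n\int_0^\infty(Z^2)'(t)\,|\{|u|>t\}|\,dt=n\int Z(u)^2 .$$
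If $\alpha=\beta=0$, the proof is complete.

**Step 4: the term $T_2$.** Use $\alpha\ge0$ and $P^2\ge\eta_\sigma|\nabla u^2|-\eta_\sigma^2u^2$. Then apply (R3) to $w=u^2$, whose volume radius is $\sigma$. This gives
$$T_2\ge\int\big(\operatorname{div}(\alpha\eta)-\alpha\eta^2\big)_\sigma u^2. \tag{8}$$

**Step 5: the term $T_3$.** Let $E(r)=\int_0^r\eta\,\theta'$. The function $E$ is nondecreasing. So is $H-E$, because $(H-E)'=(2\theta+\beta-\eta)\theta'\ge0$ by Lemma 5. Since $\eta$ and $\theta$ are nondecreasing, $\eta_\sigma(\theta_\rho-\theta_\sigma)\le E_\rho-E_\sigma$. Hence, pointwise,
$$\begin{aligned}
&2L(u)(H_\rho-H_\sigma)-\eta_\sigma^2u^2(\theta_\rho-\theta_\sigma)\\
&\qquad\ge2L(u)\big[(H-E)_\rho-(H-E)_\sigma\big]+\big(2L(u)-\eta_\sigma u^2\big)(E_\rho-E_\sigma).
\end{aligned} \tag{9}$$
We have $s(t)\ge\sigma$ for $t<|u|$ and $s(t)\le\sigma$ for $t\ge|u|$. Therefore
$$2L(u)-\eta_\sigma u^2=\int_0^\infty2t\,\big(\eta(s(t))-\eta_\sigma\big)_+\,dt .$$
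Like $2L(u)$, this is a nonnegative nonincreasing function of $\sigma$. By (R1), both terms on the right of (9) have nonnegative integrals. Thus
$$T_3\ge\int2L(u)(\operatorname{div}\theta)_\sigma-\theta_\sigma\eta_\sigma^2u^2=\int\big(\operatorname{div}(\theta\eta)-\theta\eta^2\big)_\sigma u^2. \tag{10}$$
For the equality, note that by (R2) the two divergence terms both integrate to $\int_0^\infty2t\,(\theta\eta)(s(t))\,|\partial B_{s(t)}|\,dt$.

Since $\alpha+\beta\theta=V$, inequality (4) follows from (7), Step 3, (8), (10) and (2). ∎

## 4. The eigenfunctions of the ball are admissible

Put $N=n+1$ and $d=n+2$. Let $j_{\mu,i}$ be the positive zeros of the Bessel function $J_\mu$, and let $j=j_{n/2,1}$. For $b>0$ and $0<r<j$ define $A(r)=r^{-n/2}J_{n/2}(r)$ and
$$f=\frac{J_{n/2+1}(r)}{J_{n/2}(r)},\quad f_1=\frac{J_{n/2+2}(r)}{J_{n/2+1}(r)},\quad g=\frac{bI_{n/2+1}(br)}{I_{n/2}(br)},\quad g_1=\frac{bI_{n/2+2}(br)}{I_{n/2+1}(br)} .$$
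The Bessel equation and recurrences [21] give $A''+NA'/r=-A$, $A'=-fA$, and
$$f'=1+f^2-\frac{Nf}r,\qquad g'=b^2-g^2-\frac{Ng}r,\qquad g_1'=b^2-g_1^2-\frac{(d+1)g_1}r, \tag{11}$$
$$\frac1f=\frac dr-f_1,\qquad\frac{b^2}g=\frac dr+g_1. \tag{12}$$
We also use the expansions
$$\frac{J_{\mu+1}(r)}{J_\mu(r)}=\sum_i\frac{2r}{j_{\mu,i}^2-r^2},\qquad\frac{I_{\mu+1}(r)}{I_\mu(r)}=\sum_i\frac{2r}{j_{\mu,i}^2+r^2},$$
and the fact that $j_{\mu,i}$ increases with $\mu$ [21, Ch. XV]. They show that:

- $f/r$ and $f_1/r$ increase from $1/d$ and $1/(d+2)$, and $f\to\infty$ as $r\to j$;
- $g/r$ and $g_1/r$ decrease from $b^2/d$ and $b^2/(d+2)$;
- $rg_1$ increases, and $g_1<g$.

In particular $g\le b^2f$, $f_1'\ge f_1/r\ge1/(d+2)$, and $g_1'\le g_1/r$.

### 4.1 Buckling

Take $R=j$, $\tau=-1$ and $v(r)=\int_r^RsA(s)\,ds$. Then $q=A$, $V=0$ and $k=f/r$. So $v$ is admissible with $\alpha=\beta=0$, and $\Delta^2v+\Delta v=0$ by (2). We call this the case $b=0$.

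### 4.2 Vibration

Let $b>0$ and $\tau=b^2-1$. Rayleigh's problem is the case $b=1$.

The function $rf-rg/b^2=r^2\big(f/r-g/(b^2r)\big)$ increases strictly from $0$ to $\infty$ on $(0,j)$. Hence there is a unique $R=R(b)\in(0,j)$, continuous in $b$, such that
$$Rf(R)-Rg(R)/b^2=n(1+b^{-2}). \tag{13}$$
In particular $Rf(R)>n$. Since $J_{n/2-1}/J_{n/2}=n/r-f$, it follows that $R>j_{n/2-1,1}$. Also $R\to j$ as $b\to0$. Therefore
$$b\mapsto(b^2-1)R(b)^2\quad\text{takes every value in }(-j^2,\infty). \tag{14}$$

Let $C$ be the multiple of $r^{-n/2}I_{n/2}(br)$ with $C(R)=A(R)$. Then $C''+NC'/r=b^2C$ and $C'=gC$. Set
$$v=v_1+v_2,\qquad v_1=nA+rA',\qquad v_2=(nC+rC')/b^2 .$$
We have $v_1'=-rA$ and $v_2'=rC$, so $\Delta v_1=-v_1$ and $\Delta v_2=b^2v_2$. Hence
$$\Delta^2v-\tau\Delta v=b^2v. \tag{15}$$
Moreover $q=A-C$, so $v'(R)=0$, and (13) says that $v(R)=0$.

Put
$$y=\frac CA,\qquad\omega=f+g,\qquad a=\frac{1+b^2}\omega,\qquad a_R=a(R).$$
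Since $y'=\omega y$ and $y(R)=1$, we have $0<y<1$ and $q>0$ on $[0,R)$. The definitions and (11) give
$$\theta=\frac{f+yg}{1-y},\qquad V=\frac{b^2+y}{1-y},\qquad\frac{\omega'}\omega=a+f-g-\frac Nr. \tag{16}$$

**Lemma 7.** *On $(0,R)$ we have $V'\le a_R\,\theta'$ and $V'\le a_RR\,k'$.*

*Proof.* Let $\ell=1$ or $\ell=1/r$, and put $F=\ell f$ and $G=\ell g$. By (16), $V'=(1+b^2)\omega y/(1-y)^2>0$ and
$$\Psi:=(1+b^2)\frac{(\ell\theta)'}{V'}=F+G+\frac{1-y}{\omega y}(F'+yG').$$
Both claims say that $\Psi\ge\Psi(R)=\ell(R)\omega(R)$. So it suffices to prove $\Psi'\le0$. Differentiating and using (16), we find
$$\Psi'=\frac{1-y}{\omega y}(S_F+yS_G),$$
where
$$S_F=F''-\Big(2f-\frac Nr+a\Big)F',\qquad S_G=G''+\Big(2g+\frac Nr-a\Big)G'.$$

*The case $\ell=1/r$.* By (11) and (12),
$$rF'=1+f^2-dF=f(f-f_1),\qquad rG'=b^2-g^2-dG=g(g_1-g).$$
Differentiating the first form of each identity, and then using the second, gives
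$$S_F=2F^2-\frac{2F'}r-aF'=\frac{2Ff_1}r-aF',\qquad S_G=-2G^2-\frac{2G'}r-aG'=-\frac{2Gg_1}r-aG'.$$
By (12), $1/F=d-rf_1$ and $b^2/G=d+rg_1$. Hence
$$F'=F^2(rf_1)'\ge2F^2f_1,\qquad0\le-G'=G^2(rg_1)'/b^2\le2G^2g_1/b^2 .$$
From $g\le b^2f$ we get $1/f\le a\le b^2/g$. Thus $S_F\le0$ and $S_G\le0$.

*The case $\ell=1$.* Differentiating (11) gives $S_F+yS_G=-a\mathcal E/r^2$, where
$$\mathcal E=r^2(f'+yg')-\frac{N(f+g)(f+yg)}{1+b^2}.$$
Put $X=r^2g_1'$. Differentiating (12) gives
$$r^2f'=f^2(d+r^2f_1'),\qquad r^2g'=\frac{g^2}{b^2}(d-X). \tag{17}$$
Since $d=N+1$, it follows that
$$\mathcal E=\frac{Nb^2}{1+b^2}\Big(f-\frac g{b^2}\Big)\Big(f-\frac{yg}{b^2}\Big)+f^2(1+r^2f_1')-y\,\frac{g^2}{b^2}(X-1). \tag{18}$$
The first term is nonnegative. Also $X/b^2\le r^2/(d+2)\le r^2f_1'$. If $b\le1$, then $g\le f$, so the second term dominates the third and $\mathcal E\ge0$. The case $b>1$, which is needed only for positive tension, is Lemma 9 below. ∎

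**Proposition 8.** *For every $b>0$, the profile $v$ is admissible.*

*Proof.* By (16),
$$k=\frac{f/r+C'/(rA)}{1-y}.$$
The functions $f/r$, $C'/r$, $1/A$ and $y$ are positive and increasing. Hence so is $k$.

If $a_RR<1$, take $\beta=0$. Then $\alpha=V>0$, and $\alpha'\le2k'$ by Lemma 7.

If $a_RR\ge1$, take $\beta=a_R$. Then $\alpha$ is nonincreasing by Lemma 7, so we only need its limit at $R$ to be nonnegative. By (16),
$$\alpha=a_R\frac{\omega(R)-\omega}{1-y}+a_Rg-1\ \longrightarrow\ a_R\Big(a_R+f(R)-\frac NR\Big)-1\qquad(r\to R).$$
Equation (13) is equivalent to $f(R)=n/R+1/a_R$. So the limit equals $a_R(a_R-1/R)\ge0$. ∎

### 4.3 Positive tension

**Lemma 9.** *The function $\mathcal E$ in (18) is nonnegative on $(0,R)$ for every $b>0$.*

*Proof.* **(a) A lower bound for $f'$.** We claim that
$$A(r)f'(r)\ge NA(R)/R^2. \tag{19}$$
Let $A_1=Af/r$, so that $A_1'=-f_1A_1$, and let $z=r^2/(d(d+2))$. By (12) and (17), $z<1$ and
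$$\frac{rf'}f=\frac{d+r^2f_1'}{d-rf_1}\ge\frac{1+z}{1-z}\ge e^{2z}.$$
Since $d\ge4$,
$$\frac{A_1(r)}{A_1(R)}\ge\exp\frac{R^2-r^2}{2(d+2)}\ge\exp\frac{2(R^2-r^2)}{d(d+2)} .$$
Multiplying these bounds gives $Af'\ge A_1(R)\exp\big(2R^2/(d(d+2))\big)$.

Rayleigh's formula $\sum_ij_{n/2-1,i}^{-4}=1/(2n^2(n+2))$ [21, §15.51] gives $R^4>2n^2(n+2)$. For $n\ge2$ we therefore have
$$\frac{2R^2}{d(d+2)}>\frac{2\sqrt2\,n}{(n+4)\sqrt{n+2}}\ge\frac{2\sqrt2}{3\sqrt{n+2}}\ge\frac1{\sqrt{n(n+1)}}\ge\log\frac Nn .$$
Finally, $A_1(R)\ge nA(R)/R^2$ because $Rf(R)>n$. This proves (19).

**(b) Upper bounds for $y$.** Put $Y=rg_1$ and
$$\chi=\frac Y{d+Y}=\frac{gg_1}{b^2}=\frac{I_{n/2+2}(br)}{I_{n/2}(br)}\in(0,1).$$
The function $C\chi/r^2$ is a positive multiple of $r^{-n/2-2}I_{n/2+2}(br)$, so it increases. If $Y(r)\ge2$, then $sg(s)\ge2$ on $[r,R]$, so $C(s)/s^2$ increases there. Since $C(R)=A(R)$, (19) yields
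$$Ny\chi\le r^2f'\quad\text{always},\qquad Ny\le r^2f'\quad\text{if }Y\ge2. \tag{20}$$

**(c) An upper bound for $X$.** By (11), $b^2r^2=X+Y^2+(d+1)Y$. Since $rY'=X+Y$, differentiation gives
$$rX'=(d+1)Y-(N+2Y)X .$$
Let $\varphi>0$ solve $r\varphi'=(N+2Y)\varphi$, so that $\varphi(0+)=0$. Then $(\varphi X)'=\frac{(d+1)Y}{N+2Y}\varphi'$. As $Y$ increases, integration gives
$$0\le X\le\frac{(d+1)Y}{N+2Y}.$$
Also $X\le Y$, so $Y(Y+d)\le b^2r^2\le Y(Y+d+2)$. By (12), $g/b^2=r/(d+Y)$.

Put $U=(g^2/b^2)(X-1)$. If $Y\le1$, then $U\le0$, and $\mathcal E\ge0$ by (18). If $Y\ge1$, the preceding bounds give
$$U\le N\chi\,\frac{Y+d+2}{Y+d}\cdot\frac{Y-1}{N+2Y}. \tag{21}$$

**(d) The range $1\le Y\le2$.** The two fractions in (21) are at most $(d+3)/(d+1)$ and $1/(d+3)$. Hence $U\le N\chi/d$. By (20) and (17),
$$yU\le r^2f'/d\le f^2(1+r^2f_1'),$$
and so $\mathcal E\ge0$.

**(e) The range $Y\ge2$.** Since $(Y-1)(Y+d+2)\le Y(N+2Y)$, (21) gives $U\le N\chi^2$. Also $g/b^2=(1-\chi)r/d\le(1-\chi)f$. So the first term in (18) is at least $N\chi^2f^2b^2/(1+b^2)$. Moreover,
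$$\frac{N\chi^2}{1+b^2}\le\frac{N\chi^2r^2}{Y(Y+d)}\le\frac{d\,r^2}{(d+Y)^2}\le\frac{d(d+2Y)}{(d+Y)^2}\cdot\frac{r^2}{d+2}\le(1-\chi^2)r^2f_1'.$$
By (18), (17) and (20),
$$\mathcal E\ge f^2\big(N\chi^2+1+\chi^2r^2f_1'\big)-Ny\chi^2\ge\chi^2(r^2f'-Ny)\ge0 .\qquad∎$$

## 5. Proofs of the theorems

### The inequality in Theorems 1 and 2

Let $b\ge0$, and take $R$, $v$ and $\tau=b^2-1$ as in Section 4. The profile is admissible and satisfies (15). By Proposition 6,
$$\mathcal D(u):=Q_\tau(u)-b^2\int u^2\ge0\qquad\text{if }u\in H^2(\mathbb R^n)\text{ and }|\{u\ne0\}|<|B_R|. \tag{22}$$
If $|\Omega|=|B_R|$, this applies to every $u\in C_c^\infty(\Omega)$. By density, $\Gamma_\tau(\Omega)\ge b^2$. Since $v\in H^2_0(B_R)$ satisfies (15), we have $\Gamma_\tau(B_R)=b^2$.

The case $b=0$ recovers $\Lambda(B_1)=j^2$. By (14) and the scaling law $\Gamma_\tau(t\Omega)=t^{-4}\Gamma_{t^2\tau}(\Omega)$, the values $b\ge0$ cover every volume and every $\tau\ge-\Lambda(\Omega^*)$. ∎

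### The equality cases

Keep this normalization and suppose that $\Gamma_\tau(\Omega)=b^2$. Let $u$ be a minimizer, extended by zero, and let $D=\{u\ne0\}$. Then $\mathcal D(u)=0$.

First, $|D|=|\Omega|$. Otherwise (22) applies to $u+\varepsilon\psi$ for every test function $\psi$ with small support. This gives $(\Delta+1)(\Delta-b^2)u=0$ in $\mathbb R^n$, and the Fourier transform forces $u=0$.

For $1<\lambda\le2$, apply Proposition 6 to $u_\lambda(x)=u(\lambda x)$, and let $W_\lambda$ be the corresponding function. Since $W_\lambda\ge k(0)u_\lambda^2/2$, there are $c,t_0>0$, independent of $\lambda$, such that $2\theta(r_{W_\lambda}(t))\ge c$ for $t<t_0$. By (4),
$$c\int_0^{t_0}\delta_{W_\lambda}(t)\,dt\le\mathcal D(u_\lambda)\to0\qquad(\lambda\downarrow1).$$
So we can choose $t_\lambda\to0$ with $\delta_{W_\lambda}(t_\lambda)\to0$.

Up to null sets, the dilated set $\lambda\{W_\lambda>t_\lambda\}$ contains $\{k(0)u^2>2t_\lambda\}$ and is contained in $D$. These sets therefore converge to $D$ in measure. Lower semicontinuity of perimeter gives $\operatorname{Per}D\le|\partial B_R|$. By the equality case of the isoperimetric inequality [12, Theorem 14.1], $D$ is a ball up to a null set, and hence so is $\Omega$. Since $\Omega$ is open, after a translation $\Omega\subset B_R$.

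Thus $u$ is a first eigenfunction of $B_R$. A nonzero component of spherical degree $l$ would require, with $\mu=n/2-1+l$,
$$J_{\mu+1}(R)I_\mu(bR)+bJ_\mu(R)I_{\mu+1}(bR)=0\quad(b>0),\qquad J_{\mu+1}(R)=0\quad(b=0).$$
This is impossible for $l\ge1$, because $R\le j$. Hence $u$ is a multiple of $v$. We conclude that equality holds exactly when, up to translation, $\Omega\subset B_R$ and $v\in H^2_0(\Omega)$.

We finish as in [8]. By Hedberg and Wolff [11, Theorem 5], a function in $H^2(\mathbb R^n)$ belongs to $H_0^2(\Omega)$ exactly when, outside $\Omega$, it vanishes up to a set of zero $H^2$-capacity and its gradient vanishes up to a set of zero $H^1$-capacity. The zero extension of $v$ is $C^1$ and is positive in $B_R$. Sets of zero $H^2$-capacity have zero $H^1$-capacity. So $v\in H^2_0(\Omega)$ if and only if $B_R\setminus\Omega$ has zero $H^2$-capacity. ∎

### Proof of Theorem 3

Take $\tau=0$ and $v=(R^2-r^2)^2$. Then $k=2/(R^2-r^2)$ and $V=(n+2)k$. With $\beta=(n+2)/R$ we get
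$$\alpha=\frac{2(n+2)}{R(R+r)},$$
so $v$ is admissible. Since $\Delta^2v=8n(n+2)$, Cauchy–Schwarz and Proposition 6 give, for $u\in C_c^\infty(\Omega)$,
$$\Big(\int|u|\Big)^2\le\int_Dv(\sigma)\int_D\frac{u^2}{v(\sigma)}\le\frac{\int_{B_R}v}{8n(n+2)}\int(\Delta u)^2 .$$
Here $\int_{B_R}v=8|B_R|R^4/((n+2)(n+4))$. The inequality extends to $H_0^2(\Omega)$ by density, and $u=v$ gives equality on $B_R$. ∎

### Proof of Theorem 4

Brendle's isoperimetric inequality [6] states that
$$\operatorname{Per}S\ge n(\nu|B_1|)^{1/n}\operatorname{vol}(S)^{1-1/n}$$
for bounded smooth domains $S$ in such a manifold. It extends by approximation to bounded sets of finite perimeter.

Divide volume and perimeter by $\nu$. This does not change the eigenvalues, and the isoperimetric inequality takes its Euclidean form. Thus (R1)–(R3) hold, with ties broken by the distance from a point.

Bochner's formula gives $\int(\Delta u)^2\ge\int|D^2u|^2$ for $u\in C_c^\infty(\Omega)$. So (6) holds with "$\ge$", and the rest of the proof of Proposition 6 is unchanged. The two eigenvalues of $\Omega$ are therefore at least those of a Euclidean ball of volume $\operatorname{vol}(\Omega)/\nu$. Scaling gives the theorem. ∎
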